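\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\Cos}{\mathcal C}
\newcommand{\li}{\operatorname{li}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Non-geometric solutions of the Selberg trace formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Selberg trace formula has no converse theorem. In every
sufficiently large genus we construct sequences of eigenvalues and lengths
which satisfy the formula exactly, with positive integer multiplicities, and
belong to no hyperbolic surface. These solutions attain the error term
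$x^{3/4}/\log x$ in the prime geodesic theorem, the bound $T/\log T$ for
eigenvalue multiplicities, and the leading terms of the linear programming
bounds for the systole and the first eigenvalue. Thus the trace formula
cannot improve any of these estimates, even when integrality is used on both
sides. We can also prescribe the local statistics of the eigenvalues. The
main tool is a fixed point argument which rounds a solution by positive
measures to an exact solution by sequences.
\end{abstract}

\maketitle

\section{Introduction}

We first regard the trace formula as an equation in two unknown sequences.
We then recall the estimates which are known to follow from this equation,
and state our results, which describe solutions attaining those estimates.

Let $\T$ be the space of even real functions $f\in C_c^\infty(\R)$. Put
\[
\hat f(r)=\int_\R f(u)e^{iru}\,du,\qquad
Kf(\ell)=\sum_{k=1}^\infty\frac{\ell f(k\ell)}{\sinh(k\ell/2)},\qquad
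p(r)=2r\tanh(\pi r).
\]
Consider a closed connected oriented hyperbolic surface of genus $g$. Let
$\lambda_j=\frac14+r_j^2$ be its Laplace eigenvalues, with $r_j\geq0$ when
$r_j$ is real, and let $\ell_i$ be the lengths of its unoriented primitive
closed geodesics. Selberg's trace formula (\cite{Selberg}, see also
\cite[Chapter 9]{Buser}) says that
\begin{equation}\label{trace}
\sum_{j\geq0}\hat f(r_j)
=(g-1)\int_0^\infty\hat f(r)p(r)\,dr+\sum_{i\geq1}Kf(\ell_i)
\qquad\text{for all }f\in\T.
\end{equation}

\begin{definition}
A \emph{formal spectrum} of genus $g$ is a pair of sequences
\[
0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots,\qquad
0<\ell_1\leq\ell_2\leq\cdots
\]
tending to infinity, such that $\#\{j:\lambda_j\leq x\}/(1+x)$ is bounded
and \eqref{trace} holds. It is \emph{geometric} if it comes from a surface.
We write
\[
\Pi(\ell)=\#\{i:\ell_i\leq\ell\},\qquad m(T)=\#\{j:r_j=T\}.
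\]
\end{definition}

Several basic estimates for hyperbolic surfaces are proved from
\eqref{trace}. The prime geodesic theorem, in the form due to Randol
\cite{Randol77}, is
\begin{equation}\label{pgt}
\Pi(\ell)=\frac12\sum_{\lambda_j<1/4}\li(e^{s_j\ell})
+O\Bigl(\frac{e^{3\ell/4}}{\ell}\Bigr),
\qquad s_j=\tfrac12+\sqrt{\tfrac14-\lambda_j},
\end{equation}
with a constant depending on the surface. The remainder in Weyl's law is
$O(T/\log T)$ \cite{Hejhal,Berard}, and the multiplicities satisfy
\begin{equation}\label{mult}
m(T)\leq\bigl(2\pi(g-1)+o(1)\bigr)\frac{T}{\log T}
\qquad(T\to\infty).
\end{equation}
(We recall the proof of \eqref{mult} in Lemma \ref{mult-upper}.) Finally,
the linear programming bounds of Fortier Bourque and Petri \cite{FBP} give,
as $g\to\infty$,
\begin{equation}\label{lp}
\ell_1\leq2\log g+O(1),\qquad
\lambda_1\leq\frac14+\frac{\pi^2+o(1)}{(\log g)^2}.
\end{equation}

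The proofs of these estimates use that the multiplicities in \eqref{trace}
are positive, but not that they are integers. This leaves two questions. Is
every formal spectrum geometric? If not, does integrality at least force an
improvement of \eqref{pgt}, \eqref{mult} or \eqref{lp}? We answer both in
the negative.

\begin{theorem}\label{main}
Let $\eps>0$. For every $g$ sufficiently large in terms of $\eps$ there is a
formal spectrum of genus $g$, with $\lambda_1>\frac14$, such that:
\begin{enumerate}
\item $\displaystyle\limsup_{\ell\to\infty}\ \ell e^{-3\ell/4}
\bigl|\Pi(\ell)-\tfrac12\li(e^\ell)\bigr|>0$;
\item $\displaystyle\limsup_{T\to\infty}\ m(T)\frac{\log T}{T}
\geq(1-\eps)\,2\pi(g-1)$;
\item $\ell_1=2\log g+O_\eps(1)$, and $\ell_1$ has multiplicity
$\gg_\eps g^2/\log g$;
\item every length greater than $\ell_1$ has multiplicity one.
\end{enumerate}
\end{theorem}

A theorem of Randol (\cite{Randol80}, see also \cite[\S3.7]{Buser}) states
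that every closed hyperbolic surface has arbitrarily large sets of distinct
primitive closed geodesics of equal length. Part (4) therefore gives the
following.

\begin{corollary}
In every sufficiently large genus there is a formal spectrum which is not
geometric.
\end{corollary}

The next theorem treats the remaining bound in \eqref{lp}.

\begin{theorem}\label{gap}
Let $\eps>0$. For every $g$ sufficiently large in terms of $\eps$ there is a
formal spectrum of genus $g$ with
\[
\lambda_1\geq\frac14+\frac{(1-\eps)\pi^2}{(\log g)^2}.
\]
\end{theorem}

We also show that \eqref{trace} leaves the spacings between eigenvalues
free.

\begin{theorem}\label{spacings}
Let $C\geq1$, and let $0<y_1\leq y_2\leq\cdots$ satisfy
\[
\bigl|\#\{j:y_j\leq y\}-y\bigr|\leq C(1+y)^{1/3}\qquad(y\geq0).
\]
For every $g$ sufficiently large in terms of $C$ there is a formal spectrum
of genus $g$, with all lengths distinct, such that
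\[
(g-1)(\lambda_{j+1}-\lambda_j)=(1+o(1))(y_{j+1}-y_j)\qquad(j\to\infty).
\]
\end{theorem}

Taking $y_j=j$ gives eigenvalues which are asymptotically equally spaced. To
get Poisson statistics, cut $[0,\infty)$ into intervals of slowly growing
integer length and put $k$ independent uniform points in each interval of
length $k$. So the random matrix statistics predicted for generic surfaces
\cite{BGS} do not follow from the trace formula together with simplicity of
the length spectrum.

Implicit constants below are absolute unless a dependence is indicated.

\subsection{Solutions by measures}

The three theorems are deduced from a statement which compares \eqref{trace}
with its linear relaxation.

\begin{definition}
A \emph{measure solution} of genus $g$ is a pair $(\sigma,\nu)$ of
nonnegative locally finite measures on $[0,\infty)$ such that
$\sigma(\{0\})=0$, the ratio $\sigma([0,r])/(1+r)^2$ is bounded, $\nu$
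vanishes near $0$, and
\begin{equation}\label{relaxed}
\hat f(i/2)+\int\hat f\,d\sigma
=(g-1)\int_0^\infty\hat fp\,dr+\int Kf\,d\nu
\qquad\text{for all }f\in\T.
\end{equation}
\end{definition}

We show that a measure solution can be rounded as soon as both measures have
a small amount of density to spare.

\begin{theorem}\label{rounding}
There is an absolute constant $C_0$ with the following property. Let
$L\geq20$ and $M\geq1$. Let $(\sigma,\nu)$ be a measure solution of genus
$g$ with $\nu$ supported on $[L,\infty)$, and suppose that
\begin{equation}\label{slack}
\sigma\geq2C_0ML^3p(r)\,dr\ \text{ on }[0,\infty),\qquad
\nu\geq2C_0Me^{3\ell/5}\,d\ell\ \text{ on }[L,\infty).
\end{equation}
Let $D\colon[0,\infty)\to\mathbb Z$ be nondecreasing and right-continuous,
with $D(0)=0$ and
\begin{equation}\label{pattern}
|D(y)-y|\leq M(1+r)^{2/3}\qquad
\text{whenever }r\geq0\text{ and }0\leq y\leq2\sigma([0,r]).
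\end{equation}
Then there are continuous functions $\alpha$ on $[0,\infty)$ and $\beta$ on
$[L,\infty)$ with
\begin{equation}\label{corrections}
|\alpha(r)|\leq C_0ML^3p(r),\qquad
\lim_{r\to\infty}\frac{\alpha(r)}{r}=0,\qquad
|\beta(\ell)|\leq C_0Me^{3\ell/5},
\end{equation}
and a formal spectrum of genus $g$ with $\lambda_1>\frac14$ and
$\ell_1\geq L$, such that for $r\geq0$ and $\ell\geq L$
\[
\#\{j\geq1:r_j\leq r\}=D\Bigl(\sigma([0,r])-\int_0^r\alpha\Bigr),\qquad
\Pi(\ell)=\Bigl\lfloor\nu([L,\ell])-\int_L^\ell\beta\Bigr\rfloor.
\]
\end{theorem}

The natural sizes of $\sigma$ and $\nu$ are $(g-1)p(r)\,dr$ and
$e^\ell\,d\ell/(2\ell)$, so \eqref{slack} is a weak requirement when $L$ is
large and $g$ is large compared with $L^3$. One can always take
$D(y)=\lfloor y\rfloor$ and $M=1$. Other choices are needed only for Theorem
\ref{spacings}.

\subsection{Prior work}

Adve \cite{Adve} proved a converse theorem for a different system of
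spectral identities, the bootstrap equations, which express the
associativity of multiplication of automorphic forms. Every solution of
those equations with discrete spectrum comes from a cocompact lattice. Our
results show that the trace formula behaves in the opposite way.

The exponent $3/4$ in \eqref{pgt} was lowered by Iwaniec \cite{Iwaniec} for
the modular surface and by Koyama \cite{Koyama} for certain compact
arithmetic surfaces, in both cases with arithmetic input. To our knowledge
it has not been lowered for a general closed surface. Theorem \ref{main}(1)
shows that a proof would need information beyond \eqref{trace}.

Fortier Bourque and Petri \cite{FBP} developed the linear programming method
for surfaces. Bonifacio, Maz\'a\v{c} and Pal \cite{BMP} applied it to
hyperbolic $3$-manifolds, and asked for the optimal bounds on the first
eigenvalue and the systole at large volume that follow from the trace
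formula. Theorems \ref{main}(3) and \ref{gap} answer the two-dimensional
version of this question, to the precision of \eqref{lp}. The multiplicity
in Theorem \ref{main}(3) has the order of Parlier's upper bound
\cite{Parlier} for the number of systoles of a surface.

The closest model for our results is the theorem of Diamond, Montgomery and
Vorhauer \cite{DMV} that the classical error term in the prime number
theorem is optimal for Beurling primes. We follow their plan of building a
continuous example and then discretizing it. For Beurling primes the
discretization need only preserve estimates. Here it must preserve an exact
identity, and both sides of the identity must become discrete.

Three other ideas that we use have precedents. Bondarenko, Radchenko and
Viazovska \cite{BRV} used a topological argument to produce exact quadrature
formulas with equal weights. The principle that sufficiently dense sets on
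the two sides of the Fourier transform together control every function
underlies the uniqueness theorems of Ramos and Sousa \cite{RS} and of
Kulikov, Nazarov and Sodin \cite{KNS}; Proposition \ref{linear} is an
elementary statement of a dual kind. Finally, as in the work of Lagarias and
Rodgers \cite{LR}, we exploit the fact that band-limited test functions
cannot distinguish a fine lattice from Lebesgue measure.

\subsection{Scope of the results}

Our theorems concern what \eqref{trace} implies. They do not decide whether
\eqref{pgt}, \eqref{mult} and \eqref{lp} are sharp for actual surfaces. We
also need $g$ to exceed an absolute constant, which we have not computed,
because the Plancherel density must absorb the correction $\alpha$ at small
$r$. We make no claim in low genus.

\subsection{Proof sketch}

Rounding the distribution functions of $\sigma$ and $\nu$ to integers
introduces two error functions, and these spoil \eqref{relaxed}. We show
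that their effect on \eqref{relaxed} equals the effect of a pair of
continuous densities $\alpha,\beta$ which are small compared with $\sigma$
and $\nu$.

An error at length $\ell$ enters the formula with weight about
$e^{-\ell/2}$. So all the errors in the lengths can be moved to the spectral
side by Fourier inversion, where they give a density $O(1+r)$. An error at
height $r$ in the spectrum is split at frequency about $L\log r$. Its low
frequencies already form a small continuous density. Its high frequencies
move to lengths greater than about $L\log r$, where the density of lengths
is a large power of $r$.

Subtracting $\alpha$ and $\beta$ before rounding would cancel the errors,
except that it also changes them. However, the new errors obey the same
bounds as the old ones and depend continuously on them in the weak-$*$
topology. The Schauder--Tychonoff theorem supplies errors which reproduce
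themselves, and this proves Theorem \ref{rounding} in \S\ref{s-rounding}.
What remains is a linear problem. We build measure solutions with the
required features in \S\ref{s-measures} and round them in \S\ref{s-proofs}.

\section{Rounding}\label{s-rounding}

In this section $L\geq20$ and $M\geq1$ are fixed. We start with two
inversion formulas. For a finite signed measure $\tau$ on $[0,\infty)$, or
an integrable function regarded as a measure, let
\[
\Cos\tau(r)=\frac1\pi\int\cos(ru)\,d\tau(u).
\]
Since $f(u)=\frac1\pi\int_0^\infty\hat f(r)\cos(ru)\,dr$ for $f\in\T$, we
have
\begin{equation}\label{cosine}
\int f\,d\tau=\int_0^\infty\hat f(r)\,\Cos\tau(r)\,dr.
\end{equation}

The second formula removes the iterates of geodesics. Put
$s(u)=u/\sinh(u/2)$, so that
\begin{equation}\label{K}
Kf(\ell)=\sum_{k\geq1}\frac1k\,(sf)(k\ell).
\end{equation}
For a locally bounded measurable function $B$ on $[0,\infty)$ vanishing on
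$[0,L)$, define
\[
JB(\ell)=\sum_{k\geq1}\frac{\mu(k)}{k^2}\,\frac{B(\ell/k)}{s(\ell/k)},
\]
where $\mu$ is the M\"obius function. The sum is locally finite, and $JB$
also vanishes on $[0,L)$.

\begin{lemma}\label{mobius}
For $f\in\T$ we have
$\int_L^\infty Kf\cdot JB\,d\ell=\int_L^\infty fB\,du$.
\end{lemma}

\begin{proof}
By \eqref{K} and the substitution $u=k\ell$, the left side equals
\[
\int_L^\infty s(u)f(u)\sum_{k\geq1}k^{-2}JB(u/k)\,du.
\]
The inner sum is $B(u)/s(u)$ by M\"obius inversion.
\end{proof}

\subsection{Replacing errors by densities}

Let $X$ be the set of pairs $e=(e_1,e_2)$ of real measurable functions on
$[0,\infty)$ and $[L,\infty)$ respectively, modulo null sets, such that
\[
|e_1(r)|\leq M(1+r)^{2/3},\qquad|e_2(\ell)|\leq1.
\]
We identify $e$ with $((1+r)^{-2/3}e_1,e_2)\in L^\infty\times L^\infty$ and
give $X$ the weak-$*$ topology. Then $X$ is convex, compact and metrizable.
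Adding $e_1$ and $e_2$ to the distribution functions of $\sigma$ and $\nu$
changes the difference between the two sides of \eqref{relaxed} by
\[
\Delta_e(f)=-\int_0^\infty e_1\,(\hat f)'\,dr+\int_L^\infty e_2\,(Kf)'\,d\ell.
\]

\begin{proposition}\label{linear}
There is an absolute constant $C_0$ such that one can assign to each $e\in X$
continuous functions $\alpha_e,\beta_e$ satisfying \eqref{corrections} and
\begin{equation}\label{linear-identity}
\Delta_e(f)=\int_0^\infty\alpha_e\hat f\,dr-\int_L^\infty\beta_e\,Kf\,d\ell
\qquad(f\in\T).
\end{equation}
For each fixed $r$ and $\ell$, the maps $e\mapsto\alpha_e(r)$ and
$e\mapsto\beta_e(\ell)$ are continuous on $X$.
\end{proposition}

\begin{proof}
We treat $e_2$, then $e_1$, and then make an adjustment at $r=0$.

Let $\tilde e(u)=\sum_{k\leq u/L}e_2(u/k)/k$, so that $|\tilde e(u)|\leq u$.
By \eqref{K} and Fourier inversion for $f$ and $f'$,
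\begin{equation}\label{length-error}
\int_L^\infty e_2\,(Kf)'\,d\ell=\int_L^\infty\tilde e\,(sf)'\,du
=\int_0^\infty\alpha_2\hat f\,dr,
\end{equation}
where
\[
\alpha_2(r)=\frac1\pi\int_L^\infty\tilde e(u)
\bigl(s'(u)\cos(ru)-r\,s(u)\sin(ru)\bigr)\,du.
\]
Both $s$ and $s'$ are $O(ue^{-u/2})$ on $[L,\infty)$. Hence $\alpha_2$ is
smooth and even, $\alpha_2(r)\ll1+|r|$, and $\alpha_2''\ll1$ on $[-1,1]$.
The Riemann--Lebesgue lemma gives $\alpha_2(r)=o(r)$.

Next extend $e_1$ to an odd function $E$ on $\R$. For $n\geq0$ let
\[
I_n=\{t\in\R:2^n\leq1+|t|<2^{n+1}\},\qquad
E_n=E\mathbf 1_{I_n},\qquad U_n=(n+1)L.
\]
Fix $\phi\in\T$ with $\phi=1$ on $[-1,1]$, and put
$\phi_n(u)=\phi(u/U_n)$ and $k_n(r)=\frac{U_n}{2\pi}\hat\phi(U_nr)$.
The Fourier transform of $f\phi_n$ is $\hat f*k_n$, so the decomposition
$f=f\phi_n+f(1-\phi_n)$ gives
\[
(\hat f)'(t)=(\hat f*k_n')(t)-2\int_0^\infty uf(u)(1-\phi_n(u))\sin(tu)\,du.
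\]
We multiply by $-\frac12E_n(t)$, integrate over $\R$, and sum over $n$.
Since $E_n$ and $k_n'$ are odd, the result is
\begin{equation}\label{spectral-error}
-\int_0^\infty e_1\,(\hat f)'\,dr
=\int_0^\infty\alpha_1\hat f\,dr+\int_0^\infty fB_1\,du,
\end{equation}
where
\[
\alpha_1=\sum_{n\geq0}E_n*k_n',\qquad
B_1(u)=u\sum_{n\geq0}(1-\phi_n(u))\int_\R E_n(t)\sin(tu)\,dt.
\]
The interchanges are justified by the next two estimates, which remain valid
with absolute values inside the sums and integrals.

The $n$th term of $B_1$ vanishes for $u\leq U_n$, and
$\int|E_n|\ll M2^{5n/3}$. So $B_1$ is continuous, vanishes on $[0,L]$, and
satisfies
\begin{equation}\label{B1-bound}
|B_1(u)|\ll Mu\sum_{n\leq u/20}2^{5n/3}\ll Mu\,e^{u/10}.
\end{equation}

For $0\leq j\leq2$ we have
$|k_n^{(j+1)}(x)|\ll U_n^{j+2}(1+U_n|x|)^{-6}$. To estimate
$\alpha_1^{(j)}(r)$, first consider the range $|t-r|\leq(1+|r|)/2$ in the
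convolutions. It meets $O(1)$ of the sets $I_n$, and for these
$U_n\ll L\log(2+|r|)$. In the complementary range we have $|t-r|>\frac12$
and $1+|t|\leq3|t-r|$, and the kernel is $O(|t-r|^{-6})$ uniformly in $n$,
so this range contributes $O(M)$ in total. Thus $\alpha_1$ is an even $C^2$
function with
\begin{equation}\label{alpha1-bound}
|\alpha_1^{(j)}(r)|\ll M(1+|r|)^{2/3}\bigl(L\log(2+|r|)\bigr)^{j+1}
\qquad(0\leq j\leq2).
\end{equation}

Because $p$ has a double zero at the origin, we must still remove the value
$c=\alpha_1(0)+\alpha_2(0)$, which is $O(ML)$. Fix a continuous function
$\eta$ supported in $[L,L+1]$ with $0\leq\eta\leq2$ and $\int\eta=1$, and
set
\[
\alpha_e=\alpha_1+\alpha_2-\pi c\,\Cos\eta,\qquad
\beta_e=-J(B_1+\pi c\,\eta).
\]
Then \eqref{linear-identity} follows from \eqref{length-error},
\eqref{spectral-error}, \eqref{cosine} and Lemma \ref{mobius}.

The function $\alpha_e$ is even, vanishes at $0$, and has second derivative
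$O(ML^3)$ on $[-1,1]$. So $\alpha_e(r)\ll ML^3r^2$ for $0\leq r\leq1$. For
$r\geq1$ we have $\alpha_e(r)\ll MLr$, and $\alpha_e(r)=o(r)$ as
$r\to\infty$. Since $p(r)\asymp\min(r^2,r)$, this proves the claims about
$\alpha_e$ in \eqref{corrections}. The function $B_1+\pi c\eta$ also obeys
the bound \eqref{B1-bound}, so
\[
|\beta_e(\ell)|\ll M\sum_{k\geq1}k^{-2}e^{\ell/(2k)}e^{\ell/(10k)}
\ll Me^{3\ell/5}.
\]

Finally, for fixed $r$ and $\ell$, each of $\alpha_e(r)$ and $\beta_e(\ell)$
has the form $\int e_1w_1+\int e_2w_2$ with $w_1,w_2$ independent of $e$.
The absolute convergence above shows that $(1+t)^{2/3}w_1(t)$ and $w_2$ are
integrable, which gives the continuity.
\end{proof}

\subsection{The fixed point}

\begin{proof}[Proof of Theorem \ref{rounding}]
Take $C_0$ from Proposition \ref{linear}. For $e\in X$ put
\[
\tilde N_e(r)=\sigma([0,r])-\int_0^r\alpha_e,\qquad
\tilde\Pi_e(\ell)=\nu([L,\ell])-\int_L^\ell\beta_e.
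\]
By \eqref{slack} and \eqref{corrections}, these functions are nonnegative,
right-continuous and strictly increasing, and
\begin{equation}\label{comparable}
\tfrac12\sigma([0,r])\leq\tilde N_e(r)\leq\tfrac32\sigma([0,r]),\qquad
\tilde\Pi_e(\ell)\geq\tfrac12\nu([L,\ell]).
\end{equation}
Hence, by \eqref{pattern}, the formula
\[
\Phi(e)=\bigl(D\circ\tilde N_e-\tilde N_e,\
\lfloor\tilde\Pi_e\rfloor-\tilde\Pi_e\bigr)
\]
defines a map from $X$ to itself.

We check that $\Phi$ is continuous. Suppose that $e^{(n)}\to e$ in $X$. Then
$\alpha_{e^{(n)}}\to\alpha_e$ pointwise, so
$\tilde N_{e^{(n)}}\to\tilde N_e$ pointwise by dominated convergence. Since
$\tilde N_e$ is strictly increasing, there are only countably many $r$ for
which $\tilde N_e(r)$ is a discontinuity of $D$. So the first component of
$\Phi(e^{(n)})$ converges almost everywhere to that of $\Phi(e)$. The same
argument applies to the second component. Dominated convergence now gives
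$\Phi(e^{(n)})\to\Phi(e)$ in the weak-$*$ topology.

By the Schauder--Tychonoff theorem, a continuous self-map of a nonempty
compact convex subset of a Hausdorff locally convex space has a fixed point.
Let $e$ be a fixed point of $\Phi$, and put
\[
\alpha=\alpha_e,\qquad\beta=\beta_e,\qquad
N=D\circ\tilde N_e,\qquad\Pi=\lfloor\tilde\Pi_e\rfloor,
\]
with $\Pi=0$ on $[0,L)$. The functions $N$ and $\Pi$ are integer-valued,
nondecreasing and right-continuous, and $N(0)=0$. By \eqref{comparable},
\eqref{slack} and \eqref{pattern}, both tend to infinity and $N(r)/(1+r)^2$
is bounded. So they are the counting functions of sequences
$0<r_1\leq r_2\leq\cdots$ and $L\leq\ell_1\leq\ell_2\leq\cdots$.

We have $N=\tilde N_e+e_1$ and $\Pi=\tilde\Pi_e+e_2$ almost everywhere.
Integration by parts and \eqref{linear-identity} give
\begin{align*}
\sum_{j\geq1}\hat f(r_j)-\sum_{i\geq1}Kf(\ell_i)
&=-\int_0^\infty N\,(\hat f)'\,dr+\int_L^\infty\Pi\,(Kf)'\,d\ell\\
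&=\int\hat f\,d\sigma-\int Kf\,d\nu
-\int_0^\infty\alpha\hat f\,dr+\int_L^\infty\beta\,Kf\,d\ell+\Delta_e(f)\\
&=\int\hat f\,d\sigma-\int Kf\,d\nu.
\end{align*}
With $r_0=i/2$, equation \eqref{relaxed} turns this into \eqref{trace}.
\end{proof}

\section{Constructing measure solutions}\label{s-measures}

We obtain measure solutions by perturbing the Plancherel measure. The first
subsection reduces this to finding a perturbation with a small Fourier
transform. The second constructs three such perturbations, one each for the
prime geodesic theorem, the multiplicities, and the first eigenvalue.

Let $\rho$ be a real measure on $[0,\infty)$ with $\rho(\{0\})=0$ and
$|\rho|([0,r])/(1+r)^2$ bounded, and let $B$ be a continuous real function
on $[0,\infty)$. We call $(\rho,B)$ a \emph{Fourier pair} if
\[
\int\hat f\,d\rho=\int_0^\infty fB\,du\qquad(f\in\T).
\]
We write $\delta_x$ for the unit mass at $x$, and note that
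$\min(1,r^2)\leq p(r)$ for $r\geq0$.

\subsection{Removing the short lengths}

\begin{lemma}\label{moments}
Let $A\geq1$ and $L\geq20$, and let $\tau$ be a signed measure on
$[0,\infty)$ with
\[
\int\bigl(1+(u-L)^2\bigr)\,d|\tau|(u)\leq Ae^{L/2}.
\]
Then there is a step function $b$ with compact support in $[L,\infty)$ such
that $|b(u)|\leq e^{u/2}/10$ and
\[
|\Cos(\tau+b\,du)(r)|\ll_Ae^{L/2}\min(1,r^2).
\]
\end{lemma}

\begin{proof}
For $H\geq1$, let $b$ be constant on each of $[L+H,L+H+1)$ and
$[L+H+1,L+H+2)$ and zero elsewhere. Choose the two constants so that
$\tau'=\tau+b\,du$ satisfies
\[
\int d\tau'=\int(u-L)\,d\tau'=0.
\]
The constants are $O(AHe^{L/2})$. Hence $|b(u)|\leq e^{u/2}/10$ once $H$ is
large in terms of $A$. Fix such an $H$. Then
$\int(1+(u-L)^2)\,d|\tau'|\ll_Ae^{L/2}$, which gives
$|\Cos\tau'|\ll_Ae^{L/2}$. The bound with $r^2$ follows on integrating
\[
\cos(ru)=\cos(rL)-r(u-L)\sin(rL)+O\bigl(r^2(u-L)^2\bigr)
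\]
against $\tau'$.
\end{proof}

\begin{proposition}\label{assembly}
There are absolute constants $L_0\geq20$ and $C_1$ with the following
property. Let $L\geq L_0$ and $0\leq\kappa\leq e^L/L$, and let $(\rho,B)$ be
a Fourier pair with $|B(u)|\leq e^{u/2}/10$ for all $u\geq0$. Then there are
a continuous function $\omega$ on $[0,\infty)$ and a locally bounded
function $v$ on $[L,\infty)$ such that, for every $g$, the measures
\begin{equation}\label{assembled}
\sigma=\bigl((g-1)p+\omega\bigr)\,dr+\rho,\qquad
\nu=\kappa\delta_L+v\,d\ell
\end{equation}
satisfy \eqref{relaxed}. Moreover
\[
|\omega(r)|\leq C_1e^{L/2}\min(1,r^2),\qquad v(\ell)\geq\frac{e^\ell}{4\ell},
\]
and as $\ell\to\infty$
\begin{equation}\label{v-asymptotic}
v(\ell)=\frac{e^\ell}{2\ell}\bigl(1+e^{-\ell/2}B(\ell)+o(1)\bigr).
\end{equation}
\end{proposition}

In particular, \eqref{assembled} is a measure solution whenever
$\sigma\geq0$.

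\begin{proof}
The measure
\[
\tau=-\bigl(2\cosh(u/2)+B(u)\bigr)\mathbf 1_{[0,L)}(u)\,du
+\kappa\sum_{k\geq1}\frac{L}{\sinh(kL/2)}\,\delta_{kL}
\]
satisfies the hypothesis of Lemma \ref{moments} with $A$ absolute. Take $b$
from that lemma and put
\[
\omega=\Cos(\tau+b\,du),\qquad
G(u)=\bigl(2\cosh(u/2)+B(u)+b(u)\bigr)\mathbf 1_{[L,\infty)}(u),\qquad v=JG.
\]
The bound on $\omega$ is immediate. We have
$\hat f(i/2)=\int_0^\infty2\cosh(u/2)f(u)\,du$, so \eqref{cosine} and Lemma
\ref{mobius} give
\[
\hat f(i/2)+\int_0^\infty\omega\hat f\,dr+\int\hat f\,d\rho
=\kappa Kf(L)+\int_L^\infty fG\,du=\int Kf\,d\nu.
\]
This is \eqref{relaxed}.

Since $G(u)\ll e^{u/2}$, the terms with $k\geq2$ in $JG(\ell)$ contribute
\[
\ll\frac1\ell\sum_{2\leq k\leq\ell}\frac{e^{\ell/k}}{k}
\ll\frac{e^{\ell/2}}{\ell}.
\]
Therefore
\[
v(\ell)=\frac{e^\ell}{2\ell}
\Bigl(1+e^{-\ell/2}\bigl(B(\ell)+b(\ell)\bigr)+O(e^{-\ell/2})\Bigr)
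\qquad(\ell\geq L).
\]
This gives the lower bound on $v$ if $L_0$ is large. It also gives
\eqref{v-asymptotic}, because $b$ has compact support.
\end{proof}

\subsection{Three Fourier pairs}

The first pair increases the density of lengths by a constant factor on
intervals of width about $e^{-\ell/4}$.

\begin{lemma}\label{bumps}
There is a Fourier pair $(\rho_1,B_1)$ with $|\rho_1|\leq p\,dr$ and
$|B_1(u)|\leq e^{u/2}/20$, together with a constant $c>0$ and a sequence
$a_n\to\infty$, such that
\[
B_1(u)\geq ce^{u/2}\qquad\text{for }a_n\leq u\leq a_n+ce^{-a_n/4}.
\]
\end{lemma}

\begin{proof}
Let $F$ be the third derivative of a nonzero real function in
$C_c^\infty((0,1))$. Then $\hat F(\xi)\ll\min(|\xi|^3,|\xi|^{-1})$, and $F$
is positive on some interval. Put $T_n=e^{n/4}$ and, for a small constant
$\theta>0$,
\[
B_1(u)=\theta\sum_{n\geq1}T_n^2\,F\bigl(T_n(u-n)\bigr).
\]
The $n$th term is supported in $(n,n+1)$, where $T_n^2\asymp e^{u/2}$. This
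gives both claims about $B_1$. The image under $\Cos$ of the $n$th term is
\[
\ll\theta T_n|\hat F(r/T_n)|
\ll\theta r\min\bigl((r/T_n)^2,(T_n/r)^2\bigr).
\]
The sum of these bounds over $n$ is $O(\theta\min(r^3,r))$, which is at most
$p(r)$ if $\theta$ is small. Let $\rho_1$ be the measure whose density is
the sum of these images. Then $(\rho_1,B_1)$ is a Fourier pair by
\eqref{cosine} and dominated convergence.
\end{proof}

The other two pairs replace part of the Plancherel measure by atoms on a
lattice. Let $\chi$ be a smooth integrable function whose derivatives of all
orders are bounded, let $T\in\R$ and $V>0$, and put $d=2\pi/V$. For
$f\in\T$, Poisson summation applied to $x\mapsto\hat f(T+x)\chi(x)$ gives
\begin{equation}\label{poisson}
d\sum_{j\in\mathbb Z}\hat f(T+jd)\chi(jd)-\int_\R\hat f(T+x)\chi(x)\,dx
=\int_\R f(u)e^{iTu}\sum_{k\neq0}\hat\chi(u+kV)\,du.
\end{equation}

\begin{lemma}\label{clusters}
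For every $h>0$ there is a Fourier pair $(\rho_2,B_2)$ such that
\[
\rho_2\geq-(h+1)p\,dr,\qquad|B_2(u)|\leq e^{u/2}/20,\qquad
B_2(u)=o(e^{u/2})\ \text{ as }u\to\infty,
\]
and
\[
\limsup_{T\to\infty}\rho_2(\{T\})\frac{\log T}{T}\geq2\pi h.
\]
\end{lemma}

\begin{proof}
Let $\chi(x)=(\sin x/x)^4$, so that $0\leq\chi\leq1$ and $\hat\chi$ is even,
continuous and supported in $[-4,4]$. Let $T$ range over the numbers
$2^n\pi$ with $n\geq n_0$, where $n_0$ is large in terms of $h$. For each
such $T$ put
\[
V=2\log T+4\log\log T,\qquad d=2\pi/V,
\]
and let $\rho_T$ be the image under $r\mapsto|r|$ of the measure
\[
2hT\,\chi(r-T)\Bigl(d\sum_{j\in\mathbb Z}\delta_{T+jd}-dr\Bigr)
\]
on $\R$. It has no atom at $0$, since $\chi(-T)=0$. By \eqref{poisson},
$(\rho_T,B_T)$ is a Fourier pair with
\[
B_T(u)=4hT\cos(Tu)\sum_{k\geq1}\hat\chi(u-kV).
\]
Set $\rho_2=\sum_T\rho_T$ and $B_2=\sum_TB_T$. The total variation of
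$\rho_T$ is $O(hT)$, and its variation on $[0,T/2]$ is $O(hT^{-2})$. Hence
$\sum_T|\rho_T|([0,r])\ll h(1+r)$. The sum defining $B_2$ is locally finite,
so $(\rho_2,B_2)$ is a Fourier pair.

We have $B_T\ll hT$, and $B_T$ vanishes for $u<V-4$. So
$e^{-u/2}|B_T(u)|$ is $O(h/(\log T)^2)$ uniformly in $u$, and tends to $0$
as $u\to\infty$. The bounds $h/(\log T)^2$ are summable. This proves both
claims about $B_2$ when $n_0$ is large.

The negative part of $\rho_2$ has density
\[
2h\sum_TT\bigl(\chi(r-T)+\chi(r+T)\bigr).
\]
For given $r\geq0$ there is at most one $T$ with $|r-T|\leq\sqrt T$, and for
that $T$ we have $2T\chi(r-T)\leq(1+O(T^{-1/2}))p(r)$. In every other term
$|r\pm T|>\sqrt T$, so
\[
T\chi(r\pm T)\leq\frac{\sin^4r}{T}\leq\frac{p(r)}{T}.
\]
The density is therefore at most $h(1+O(2^{-n_0/2}))p(r)\leq(h+1)p(r)$.

All atoms of $\rho_2$ are positive, and the atom at $T$ has mass at least
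$2hTd=(2\pi h+o(1))T/\log T$.
\end{proof}

\begin{lemma}\label{comb}
Let $0<\eps<\frac14$, let $g$ be sufficiently large in terms of $\eps$, and
let $0\leq h\leq g$. Put
\[
d=\frac{1-2\eps}{1+3\eps}\cdot\frac{\pi}{\log g}.
\]
There is a smooth function $\psi$ with $0\leq\psi\leq1$ on $\R$ and
$1-\psi\leq1/g$ on $[0,1]$ such that
\[
\rho_3=h\,p(r)\psi(r)\Bigl(d\sum_{j\geq1}\delta_{jd}-dr\Bigr)
\]
belongs to a Fourier pair $(\rho_3,B_3)$ with $|B_3(u)|\leq e^{u/2}/10$.
\end{lemma}

\begin{proof}
Let $R=g^\eps$, $q=\lceil1/\eps\rceil$ and
$\psi(r)=\exp(-(r/R)^{2q})$. On $[0,1]$ we have
$1-\psi\leq R^{-2q}\leq1/g$. Apply \eqref{poisson} with $\chi=p\psi$ and
$T=0$. Since $\chi$ is even and $\chi(0)=0$, we find that $(\rho_3,B_3)$ is
a Fourier pair with
\[
B_3(u)=h\sum_{k\neq0}\hat\chi(u+kV),\qquad
V=\frac{2\pi}{d}=\frac{(1+3\eps)\log g}{\frac12-\eps}.
\]

The function $\chi$ is holomorphic on $|\operatorname{Im}r|<\frac12$. For
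$|y|\leq\frac12-\eps$ it satisfies
\[
|\chi(x+iy)|\ll_\eps(1+|x|)\exp\bigl(-\tfrac12(x/R)^{2q}\bigr).
\]
Shifting the contour gives $|\hat\chi(u)|\ll_\eps R^2e^{-(1/2-\eps)|u|}$.
Hence for $u\geq0$
\[
|B_3(u)|\ll_\eps g^{1+2\eps}\min\bigl(1,e^{-(1/2-\eps)(V-u)}\bigr)
\leq g^{-\eps}e^{u/2},
\]
which suffices for large $g$.
\end{proof}

\section{Extremal formal spectra}\label{s-proofs}

We now prove Theorems \ref{main}, \ref{gap} and \ref{spacings}. In each case
we choose a Fourier pair, form a measure solution by Proposition
\ref{assembly}, and apply Theorem \ref{rounding}. Fix an absolute constant
$L_1\geq L_0$ such that $e^\ell/(4\ell)\geq2C_0e^{3\ell/5}$ for
$\ell\geq L_1$. When $M=1$ and $L\geq L_1$, the measure $\nu$ in
\eqref{assembled} then satisfies \eqref{slack} automatically.

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\eps<1$. Put $\theta=\eps/3$, define $L$ by
$C_1e^{L/2}=\theta(g-1)$, and let
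\[
\kappa=e^L/L,\qquad h=(1-3\theta)(g-1).
\]
Then $L=2\log g+O_\eps(1)$, so $L\geq L_1$ for large $g$. Apply Proposition
\ref{assembly} to the sum $(\rho_1+\rho_2,B_1+B_2)$ of the pairs in Lemmas
\ref{bumps} and \ref{clusters}. The resulting measure $\sigma$ satisfies
\[
\sigma\geq\bigl((g-1)-\theta(g-1)-1-(h+1)\bigr)p\,dr
=\bigl(2\theta(g-1)-2\bigr)p\,dr,
\]
which is at least $2C_0L^3p\,dr$ for large $g$. Theorem \ref{rounding}, with
$M=1$ and $D(y)=\lfloor y\rfloor$, gives a formal spectrum with
$\lambda_1>\frac14$ and $\ell_1\geq L$, for which
\[
\Pi(\ell)=\Bigl\lfloor\kappa+\int_L^\ell(v-\beta)\Bigr\rfloor
\qquad(\ell\geq L).
\]

This formula shows that $\ell_1=L$, with multiplicity
$\lfloor\kappa\rfloor\gg_\eps g^2/\log g$, and that all later jumps of $\Pi$
have size $1$. This proves (3) and (4).

The atoms of $\sigma$ are those of $\rho_2$, and $\int_0^r\alpha$ is
continuous. So $m(T)\geq\rho_2(\{T\})-1$, and (2) follows from Lemma
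\ref{clusters}.

On the interval $[a_n,a_n+ce^{-a_n/4}]$ of Lemma \ref{bumps}, the estimates
\eqref{v-asymptotic} and \eqref{corrections}, together with
$B_2(\ell)=o(e^{\ell/2})$, give
\[
v(\ell)-\beta(\ell)\geq\frac{e^\ell}{2\ell}\bigl(1+c+o(1)\bigr)
\qquad(n\to\infty).
\]
The derivative of $\frac12\li(e^\ell)$ is $e^\ell/(2\ell)$. So for large $n$
the function $\Pi(\ell)-\frac12\li(e^\ell)$ increases by
$\gg e^{3a_n/4}/a_n$ across this interval. At one of the two endpoints its
absolute value is at least half of the increase, which proves (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
We may assume $\eps<\frac14$. Take $L=L_1$ and $\kappa=0$, and put
\[
A=2C_0L^3+C_1e^{L/2},\qquad h=g-1-A.
\]
Here $A$ is an absolute constant. Apply Proposition \ref{assembly} to the
pair in Lemma \ref{comb}. The measure $\sigma$ consists of nonnegative atoms
at $d,2d,\dots$ and the density
\[
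\bigl(A+h(1-\psi(r))\bigr)p(r)+\omega(r).
\]
This density is at least $2C_0L^3p(r)$, so Theorem \ref{rounding} applies
with $M=1$ and $D(y)=\lfloor y\rfloor$. On $[0,1]$ the density is $O(r^2)$,
because $h(1-\psi)\leq1$ there. So for $r<d$ we have
\[
0\leq\sigma([0,r])-\int_0^r\alpha\leq\tfrac32\sigma([0,r])\ll d^3,
\]
which is less than $1$ for large $g$. Hence $r_1\geq d$ and
$\lambda_1\geq\frac14+d^2$. Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spacings}]
Define $L$ by $C_1e^{L/2}=(g-1)/2$, and apply Proposition \ref{assembly}
with $\kappa=0$ and $(\rho,B)=(0,0)$. Then $\sigma$ has a continuous density
between $\frac12(g-1)p$ and $\frac32(g-1)p$. In particular
$\sigma([0,r])\leq2gr^2$.

Let $D(y)=\#\{j:y_j\leq y\}$. Then \eqref{pattern} holds with
$M=2Cg^{1/3}$. As $L=2\log g+O(1)$, we have $ML^3=o(g)$ and
$M=o(e^{2L/5}/L)$ as $g\to\infty$. So \eqref{slack} holds for large $g$, and
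Theorem \ref{rounding} gives a formal spectrum. Its lengths are distinct
because $\nu$ has no atoms.

The function $\tilde N(r)=\sigma([0,r])-\int_0^r\alpha$ is continuously
differentiable and strictly increasing, so $\tilde N(r_j)=y_j$ for
$j\geq1$. Since $\omega$ is bounded and $\alpha(r)=o(r)$, we have
$\tilde N'(r)=(g-1+o(1))\,2r$ as $r\to\infty$. Integrating from $r_j$ to
$r_{j+1}$ gives
\[
y_{j+1}-y_j=(g-1+o(1))(\lambda_{j+1}-\lambda_j).\qedhere
\]
\end{proof}

We close with the standard argument for \eqref{mult}. It confirms that the
constant in Theorem \ref{main}(2) is the best possible up to the factor
$1-\eps$.

\begin{lemma}\label{mult-upper}
Every formal spectrum of genus $g$ satisfies \eqref{mult}.
\end{lemma}

\begin{proof}
In this proof constants may depend on the formal spectrum and on the
auxiliary functions. Choose $\phi\in\T$ with $\phi\geq0$ and $\phi\geq1$ on
$[-1,1]$, and apply \eqref{trace} to $\phi(u-\ell)+\phi(u+\ell)$. The sum
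over eigenvalues and the integral are $O(e^{\ell/2})$. Every term on the
geometric side is nonnegative, and each $\ell_i\in[\ell-1,\ell+1]$
contributes $\gg e^{-\ell/2}$. Thus $\Pi(\ell)\ll e^\ell$.

Given $\eps>0$, choose $\theta\in(0,1)$ and $f_0\in\T$ supported in
$[-\theta,\theta]$ with $\hat f_0\geq0$ on $\R$, $\hat f_0(0)=1$ and
$f_0(0)\leq1+\eps$. The convolution square of a suitable even smooth
approximation to $\mathbf 1_{[-1/2,1/2]}$ has these properties. Let
$V=2\log T$ and apply \eqref{trace} to
\[
f(u)=\frac2Vf_0(u/V)\cos(Tu),\qquad
\hat f(r)=\hat f_0(V(r-T))+\hat f_0(V(r+T)).
\]
The real $r_j$ contribute at least $m(T)$. The finitely many non-real $r_j$
and the lengths contribute $O(e^{\theta V/2})=O(T^\theta)$. The integral
term equals $(g-1)(2T+O(1))\,2\pi f_0(0)/V$. Hence
\[
m(T)\leq(1+\eps)\,2\pi(g-1)\frac{T}{\log T}+O(T^\theta).\qedhere
\]
\end{proof}

\end{document}
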